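\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Noise}{\mathcal{W}}
\newcommand{\Wien}{\mathsf{W}}
\newcommand{\Law}{\mathcal{L}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\eps}{\varepsilon}

\title{A Short Proof of Ergodicity for Stochastic Differential Equations
with Additive Fractional Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Hairer's theorem that a dissipative SDE with
non-degenerate additive fractional noise has a unique stationary solution, which
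attracts all solutions in total variation at an algebraic rate. We write the
fractional Brownian motion as a sequence of i.i.d.\ bumps plus an independent
remainder. Given the remainder, the solution is a Markov chain and Doeblin's
coupling applies. The argument is the same for every Hurst parameter. It also
shows that, under Hairer's hypotheses, the convergence is exponential.
\end{abstract}

\tableofcontents

\section{Introduction and main result}

This paper concerns the approach to equilibrium of differential equations forced
by fractional Brownian motion (fBm). The fBm with Hurst parameter $H\in(0,1)$ is
the continuous centred Gaussian process with $B_0=0$ and
\begin{equation}\label{e:fbm}
\E|B_t-B_s|^2=|t-s|^{2H}\;,\qquad s,t\in\R\;.
\end{equation}
Unless $H=\frac12$, its increments are correlated over arbitrarily long times,
and the equations that it drives do not define Markov processes.

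The basic ergodic theorem for such equations is due to Hairer \cite{Hai}. His
proof couples the Wiener processes that underlie two copies of the noise. Each
attempt to bring the two solutions together changes the entire future of the
noise. Keeping them together therefore takes an infinite sequence of further
couplings, and each failure must be followed by a waiting period during which
the memory fades. This scheme was extended to multiplicative noise in
\cite{FP,DPT}. Uniqueness of the stationary solution, without a rate, can also be
derived from a strong Feller property \cite{HO,HP}. Faster rates are known for
drifts that are nowhere expanding \cite{PR} or only slightly expanding
\cite{LS}, and for small singular perturbations of contractive drifts
\cite{DHL}. For the full class of drifts in \cite{Hai}, we know of no earlier
proof of a rate that avoids Hairer's scheme.

We consider the equation
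\begin{equation}\label{e:sde}\tag{SDE}
dx_t=f(x_t)\,dt+\sigma\,dB_t\;,\qquad x_t\in\R^n\;,
\end{equation}
in integral form, where $B$ has $n$ independent components satisfying
\eqref{e:fbm}. Our standing assumptions are the following.
\begin{itemize}
\item[\textbf{A1}] \emph{Stability.} For some $C_1,\kappa>0$ and all $x,y\in\R^n$,
\[
\langle f(x)-f(y),x-y\rangle\le C_1-\kappa|x-y|^2\;.
\]
\item[\textbf{A2}] \emph{Growth and regularity.} The map $f$ is locally Lipschitz,
and $|f(x)|\le C_2(1+|x|)^N$ for some $C_2>0$ and $N\ge1$.
\item[\textbf{A3}] \emph{Non-degeneracy.} The constant matrix $\sigma$ has
non-zero determinant.
\end{itemize}
The double-well drift $f(x)=x-x^3$ is an example. These assumptions are weaker
than their namesakes in \cite{Hai}, which also include a one-sided Lipschitz
bound on $f$ and a polynomial bound on $Df$. For $H>\frac12$, Hairer requires in
addition the next condition, which we use only to improve the rate.
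\begin{itemize}
\item[\textbf{A2'}] \emph{Strong regularity.} The map $f$ is globally Lipschitz.
\end{itemize}

In the two statements below, the distance to equilibrium at time $t$ is the total
variation distance between the law of the whole path $(x_{t+s})_{s\ge0}$ and the
law of the stationary solution.

\begin{theorem}[Small Hurst parameter]\label{t:small}
Let $H\le\frac12$ and assume \textbf{A1}--\textbf{A3}. Then \eqref{e:sde} has a
unique stationary solution. From any starting point, the distance to equilibrium
is $O(e^{-ct})$ for some $c>0$.
\end{theorem}

\begin{theorem}[Large Hurst parameter]\label{t:large}
Let $H>\frac12$ and assume \textbf{A1}--\textbf{A3}. Then \eqref{e:sde} has a
unique stationary solution. From any starting point, the distance to equilibrium
is $O(\exp(-ct^{2-2H}))$ for some $c>0$. If \textbf{A2'} also holds, it is
$O(e^{-ct})$.
\end{theorem}

\begin{remark}
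As in \cite{Hai}, uniqueness means uniqueness in law among solutions that do not
anticipate the noise. The rate proved there is $t^{-\gamma}$ for
$\gamma<\sup_{\alpha<H}\alpha(1-2\alpha)$. Theorem~\ref{t:main} below contains
the precise form of that result, \cite[Theorem~6.1]{Hai}, including its
dependence on the initial condition. Li and Sieber \cite{LS} asked whether
exponential convergence is lost once the drift is sufficiently expanding. For the
rate in total variation, the theorems above show that it is not.
\end{remark}

\subsection{Idea of proof and structure of the paper}

Let $h$ be a smooth bump supported in $(0,1)$. One application of the
Cauchy--Schwarz inequality in Fourier space shows that the two-sided noise can be
realised as
\[
\sigma B_t=Z_t+\sum_{k\ge0}\eta_k\,h(t-k)\;,
\]
where the $\eta_k$ are small i.i.d.\ Gaussian vectors, independent of $Z$. The
process $Z$ carries the past of the noise and all of its memory. We give the two
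solutions the same $Z$ and couple only the $\eta_k$. Changing $\eta_k$ has no
effect on the noise after time $k+1$, so two solutions that have met can be kept
together for free.

Given $Z$, the sequence $(x_k)$ is a Markov chain, and we need two facts about it.
The first is a minorisation on bounded sets. A bump displaces the solution by
$\eta_k$ and later by $-\eta_k$. In between, dissipativity shrinks a large
displacement by a fixed factor, so the two do not cancel, and Brouwer's theorem
shows that every point of the unit ball is reached. The second fact is that the
chain spends most of its time in a bounded set. This follows from Gaussian
concentration.

Several of these ingredients are borrowed. The notions of initial condition and
invariant measure, and the compactness argument for existence, follow \cite{Hai}.
Splitting an independent white component off a Gaussian process by comparing
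spectra is a known device, used for instance for persistence probabilities in
\cite{FF}. Passing from a topological controllability argument to a minorisation
is in the spirit of \cite{Shi}. The coupling is the classical one for small sets
\cite{MT}, which has been applied to Markov chains in random environments in
\cite{GR,LRT}, among others. The closest of these works is \cite{LRT}, where
contractivity up to a constant and a minorisation that is uniform in the
environment give an exponential rate, however slowly the environment mixes. There
the i.i.d.\ input is part of the model. Our contribution is to find such an input
inside the fBm and to show that it suffices to steer the equation.

Section~\ref{s:setting} defines the dynamics and constructs an invariant measure.
Section~\ref{s:coupling} builds the coupling, and Section~\ref{s:proof} concludes.
No result of \cite{Hai} is used. Apart from textbook theorems, we rely on two
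classical facts about Gaussian processes, stated in \eqref{e:past} and
\eqref{e:borell}.

\section{Construction of the dynamics}\label{s:setting}

We write $D_r$ for the closed ball of radius $r$ about the origin of $\R^n$. For a
continuous path $b$ and an integer $k\ge0$, we set
\[
\|b\|=\sup_{s\in[0,1]}|b_s|\;,\qquad (\Delta_kb)_s=b_{k+s}-b_k\;,\quad s\in[0,1]\;.
\]
Total variation is normalised so that mutually singular probability measures are
at distance~$2$. The positive constants $c$ and $C$ depend only on $H$, $f$ and
$\sigma$, and may change from line to line.

\subsection{Pathwise solutions}

All our uses of dissipativity go through the following estimate.

\begin{lemma}\label{l:apriori}
Let $K=1+\kappa+C_1+C_2$. For every continuous $b\colon[0,1]\to\R^n$ and every
$v_0\in\R^n$, the equation $\dot v=f(v+b)$ has a unique solution on $[0,1]$, and
\begin{equation}\label{e:apriori}
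|v_t|\le e^{-\kappa t}|v_0|+K\int_0^1(1+|b_s|)^N\,ds\;,\qquad t\in[0,1]\;.
\end{equation}
\end{lemma}

\begin{proof}
There is a unique local solution by \textbf{A2}. Put $r=\sqrt{1+|v|^2}$. By
\textbf{A1},
\[
r\dot r=\langle f(v+b)-f(b),v\rangle+\langle f(b),v\rangle
\le C_1+\kappa-\kappa r^2+r|f(b)|\;.
\]
Since $r\ge1$, we get $\dot r\le-\kappa r+(K-1)(1+|b|)^N$. Integrating and using
$r_0\le1+|v_0|$ gives \eqref{e:apriori}, which also excludes explosion.
\end{proof}

If $b_0=0$, then $x=v+b$ is the unique solution of
$x_t=x_0+\int_0^tf(x_s)\,ds+b_t$. We call it the solution \emph{driven by} $b$ and
write $x_1=\Phi(x_0,b)$. It depends continuously on $(x_0,b)$, by
\eqref{e:apriori} and Gronwall's lemma. If $b$ is defined on $\R_+$, iteration
gives a global solution with $x_{k+1}=\Phi(x_k,\Delta_kb)$ and
\begin{equation}\label{e:step}
|x_{k+s}|\le e^{-\kappa s}|x_k|+2K(1+\|\Delta_kb\|)^N\;,\qquad s\in[0,1]\;.
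\end{equation}

\subsection{Representation of the fBm and initial conditions}

Let $W$ be a two-sided Wiener process in $\R^n$. Its past at time $t$ is
$w_t=(W_{t+s}-W_t)_{s\le0}$. This is an element of the Polish space $\Noise$ of
continuous paths $\R_-\to\R^n$ vanishing at $0$, and its law is the Wiener measure
$\Wien$. For a suitable constant $\alpha_H$, the Mandelbrot--Van Ness formula
\cite{MVN}
\[
B_t=\alpha_H\int_\R\Bigl((t-r)_+^{H-\frac12}-(-r)_+^{H-\frac12}\Bigr)\,dW_r
\]
defines a two-sided fBm, of which we take a continuous version. The map
$W\mapsto B$ commutes with time shifts of the increments. It has a causal inverse
\cite{PT}, so that
\begin{equation}\label{e:past}
\text{$w_0$ and $B|_{\R_-}$ are almost surely measurable functions of each other.}
\end{equation}
We use \eqref{e:past} only to pass between these two descriptions of the past.

A \emph{generalised initial condition} is a probability measure $\mu$ on
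$\R^n\times\Noise$ with second marginal $\Wien$. A deterministic starting point
$x$ corresponds to $\delta_x\times\Wien$. Given $\mu$, draw $(x_0,w_0)$ from $\mu$,
draw $W|_{\R_+}$ independently, and let $x$ be the solution driven by $\sigma B$.
We denote by $Q_t\mu$ the law of $(x_t,w_t)$, which is again a generalised initial
condition, and by $\Law\mu$ the law of the path $(x_t)_{t\ge0}$. The increments of
$W$ after time $t$ are independent of $(x_t,w_t)$. Hence $Q_sQ_t=Q_{s+t}$, and
$\Law Q_t\mu$ is the law of $(x_{t+s})_{s\ge0}$.

We call $\mu$ \emph{invariant} if $Q_t\mu=\mu$ for all $t\ge0$, and we call
$\Law\mu$ a \emph{stationary solution} if $\Law Q_t\mu=\Law\mu$ for all $t\ge0$.

\begin{remark}
These are the definitions of \cite{Hai}, up to two harmless differences. There,
$\Noise$ is replaced by a subspace of full Wiener measure. Also, an invariant
measure is not required in advance to have second marginal $\Wien$. It does so
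automatically, because $w_t|_{[-t,0]}$ consists of new Wiener increments.
\end{remark}

\subsection{Existence of an invariant measure}

\begin{proposition}\label{p:exist}
There is an invariant measure $\mu_*$ with $\int|x|\,d\mu_*<\infty$.
\end{proposition}

\begin{proof}
We use the Krylov--Bogoliubov argument. For the solution started at $0$,
\eqref{e:step} gives $\sup_t\E|x_t|<\infty$, since the variables
$\|\Delta_kB\|$ are identically distributed and have all moments. The measures
$\mu_T=\frac1T\int_0^TQ_s(\delta_0\times\Wien)\,ds$ are therefore tight. Along a
sequence $T\to\infty$ they converge weakly to a generalised initial condition
$\mu_*$ with $\int|x|\,d\mu_*<\infty$.

Fix $t$ and a bounded continuous $\varphi$, and put
$\psi(x,w)=\E[\varphi(x_t,w_t)\,|\,x_0=x,\,w_0=w]$. This function is bounded,
measurable, and continuous in $x$. By Lusin's theorem for the map
$w\mapsto\psi(\cdot,w)\in C(\R^n)$, it is continuous on $\R^n\times\mathcal K$ for
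compact sets $\mathcal K$ with $\Wien(\mathcal K)$ arbitrarily close to $1$. By
Tietze's theorem it agrees there with a continuous function obeying the same
bound. All our measures have second marginal $\Wien$, so
$\int\psi\,d\mu_T\to\int\psi\,d\mu_*$. Thus $Q_t\mu_T\to Q_t\mu_*$ weakly along the
sequence. Since $\|Q_t\mu_T-\mu_T\|_\TV\le2t/T$, we get $Q_t\mu_*=\mu_*$.
\end{proof}

\section{Coupling construction}\label{s:coupling}

A \emph{bump} is a non-zero smooth function $h\colon\R\to[0,1]$ with compact
support in $(0,1)$.

\subsection{Splitting of the noise}

\begin{lemma}\label{l:split}
For every bump $h$ there are $\eps\in(0,1]$ and a continuous centred Gaussian
process $(Z_t)_{t\in\R}$ with the following property. If $(\eta_k)_{k\ge0}$ are
i.i.d.\ with law $\mathcal N(0,\eps^2\sigma\sigma^*)$ and independent of $Z$, and
\[
\xi_t=\sum_{k\ge0}\eta_k\,h(t-k)\;,
\]
then $Z+\xi$ has the law of the two-sided process $\sigma B$.
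\end{lemma}

\begin{proof}
We may assume $n=1$ and $\sigma=1$, since the general case follows by taking
independent copies and multiplying by $\sigma$. It suffices to find $\eps$ such
that
\begin{equation}\label{e:dom}
\E\Bigl(\sum_ja_j\xi_{t_j}\Bigr)^2\le\E\Bigl(\sum_ja_jB_{t_j}\Bigr)^2
\end{equation}
for all finite families of real numbers $a_j,t_j$. Indeed, the difference of the
covariances of $B$ and $\xi$ is then the covariance of a Gaussian process $Z$.
This process satisfies $\E|Z_t-Z_s|^2\le|t-s|^{2H}$, so it has a continuous
version.

Since $B_0=\xi_0=0$, we may add a term at time $0$ and assume $\sum_ja_j=0$. Let
$V$ be the right side of \eqref{e:dom} and put
$a(\lambda)=\sum_ja_je^{i\lambda t_j}$. By scaling,
$|t|^{2H}=2c_H\int_\R(1-\cos\lambda t)|\lambda|^{-1-2H}d\lambda$ for some $c_H>0$.
Therefore
\[
V=-\frac12\sum_{i,j}a_ia_j|t_i-t_j|^{2H}
=c_H\int_\R|a(\lambda)|^2|\lambda|^{-1-2H}\,d\lambda\;.
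\]
The left side of \eqref{e:dom} is $\eps^2q$, where $q=\sum_{k\ge0}\beta_k^2$ and
$\beta_k=\sum_ja_jh(t_j-k)$. The function $g=\sum_{k\ge0}\beta_kh(\cdot-k)$ is
smooth with compact support, and Fourier inversion gives
\[
q=\sum_ja_jg(t_j)=\frac1{2\pi}\int_\R\hat g(\lambda)\,a(\lambda)\,d\lambda\;.
\]
We apply the Cauchy--Schwarz inequality, the bound
$|\lambda|^{1+2H}\le1+\lambda^4$, and Plancherel's theorem. As the translates of
$h$ have disjoint supports,
\[
q^2\le\frac{V}{4\pi^2c_H}\int_\R|\hat g(\lambda)|^2(1+\lambda^4)\,d\lambda
=\frac{Vq}{2\pi c_H}\int_0^1\bigl(h^2+(h'')^2\bigr)\,ds\;.
\]
Hence $\eps^2q\le V$ for a small $\eps$ depending only on $h$ and $H$.
\end{proof}

\subsection{Hitting the unit ball}

Let $U$ be the uniform probability measure on $D_1$.

\begin{lemma}\label{l:minor}
For every $R>0$ there is a bump $h$ with the following property. If $\eta$ is a
non-degenerate Gaussian vector in $\R^n$, there is $p\in(0,1)$ such that
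\[
\prob\bigl(\Phi(x,z+\eta h)\in\cdot\,\bigr)\ge p\,U
\]
for all $x\in D_R$ and all continuous paths $z$ with $z_0=0$ and $\|z\|\le R$.
\end{lemma}

\begin{proof}
Define $A$ by
\[
(1-e^{-\kappa})A=2R+K(1+R)^N+2\;.
\]
Choose a bump $h$ such that the measure $\tau$ of $\{s\in[0,1]:h(s)\ne1\}$
satisfies $K\tau(1+R+A)^N\le1$. Fix $x$ and $z$ as in the statement, and put
$F(u)=\Phi(x,z+uh)$ for $u\in D_A$.

We first show that $F(D_A)\supset D_1$. Let $X$ be the solution started at $x$ and
driven by $z+uh$, and put $b=z-u(1-h)$. Then $v=X-b$ solves $\dot v=f(v+b)$, with
$v_0=x+u$ and $v_1=F(u)+u-z_1$. We have $|b|\le R$ where $h=1$, and $|b|\le R+A$
elsewhere. So \eqref{e:apriori} gives
\[
|F(u)+u|\le R+e^{-\kappa}(R+A)+K(1+R)^N+K\tau(1+R+A)^N\le A-1\;.
\]
For each $y\in D_1$, the continuous map $u\mapsto F(u)+u-y$ thus sends $D_A$ into
itself. By Brouwer's theorem it has a fixed point, and at that point $F(u)=y$.

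By \eqref{e:step}, all the solutions $X$ above stay in one ball, which does not
depend on $x$, $z$ or $u$. Let $\ell$ be a Lipschitz constant for $f$ on this ball.
By Gronwall's lemma, $F$ is Lipschitz on $D_A$ with constant $e^\ell$. Any Borel
set $E\subset D_1$ is the image under $F$ of $E'=\{u\in D_A:F(u)\in E\}$, so
$\Leb(E)\le e^{n\ell}\,\Leb(E')$. If $d>0$ is the minimum on $D_A$ of the density
of $\eta$, then
\[
\prob\bigl(\Phi(x,z+\eta h)\in E\bigr)\ge\prob(\eta\in E')
\ge d\,e^{-n\ell}\,\Leb(E)\;.\qedhere
\]
\end{proof}

\subsection{Time spent in a bounded set}

For an integer $m\ge1$ and a continuous path $b$, put
\[
S_m(b)=\sum_{k=0}^{2m-1}\|\Delta_kb\|\;.
\]
From now on, $\theta=\min\{1,2-2H\}$.

\begin{lemma}\label{l:conc}
There are $L,c>0$ such that $\prob(S_m(\sigma B)>Lm)\le e^{-cm^\theta}$ for all
$m\ge1$.
\end{lemma}

\begin{proof}
We use the Borell--TIS inequality \cite[Theorem~2.1.1]{AT}. If $S$ is the supremum
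of a continuous centred Gaussian process on a compact metric space, and the
variances of the process are at most $V$, then $\E S<\infty$ and
\begin{equation}\label{e:borell}
\prob(S>\E S+r)\le e^{-r^2/(2V)}\;,\qquad r>0\;.
\end{equation}
Now $S_m(\sigma B)$ is the supremum of $\sum_{k<2m}Y_k$, where
$Y_k=\langle e_k,\sigma(B_{k+s_k}-B_k)\rangle$, over all $e_k\in D_1$ and
$s_k\in[0,1]$. We always have $|\E Y_jY_k|\le C$. For $|j-k|\ge2$, \eqref{e:fbm}
gives
\[
|\E Y_jY_k|\le C\,|2H-1|\int_j^{j+1}\!\!\int_k^{k+1}|s-t|^{2H-2}\,ds\,dt\;.
\]
Summing over $j$ and $k$, the variance of $\sum_kY_k$ is at most $Cm$ if
$H\le\frac12$, and at most $Cm^{2H}$ otherwise. We may therefore take
$V=Cm^{2-\theta}$. The claim follows with $r=m$ and $L=2\,\E\|\sigma B\|+1$.
\end{proof}

The next statement is deterministic.

\begin{lemma}\label{l:count}
For every $L>0$ there is $R\ge4L$ such that the following holds for all $m\ge1$.
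If $x$ is driven by a path $b$ with $S_m(b)\le Lm$, and $|x_0|\le e^{\kappa m}$,
then $|x_k|>R$ for at most $m/4$ of the integers $k\in[m,2m)$.
\end{lemma}

\begin{proof}
Put $r_k=|x_k|^{1/N}$ and $a=e^{-\kappa/N}$. Taking $N$th roots in \eqref{e:step}
gives $r_{k+1}\le ar_k+2K(1+\|\Delta_kb\|)$, and so
\[
r_k\le a^kr_0+2K\sum_{j<k}a^{k-1-j}(1+\|\Delta_jb\|)\;.
\]
Since $a^kr_0\le1$ for $k\ge m$, we obtain $\sum_{k=m}^{2m-1}r_k\le L'm$ with
$L'=1+2K(2+L)/(1-a)$. At most $m/4$ of these terms exceed $4L'$, so we can take
$R=(4L')^N$.
\end{proof}

\subsection{Definition of the coupling}\label{s:def}

We fix the parameters in the following order: $L$ from Lemma~\ref{l:conc}, $R$
from Lemma~\ref{l:count}, $h$ from Lemma~\ref{l:minor}, $\eps$ and $Z$ from
Lemma~\ref{l:split}, and finally $p$ from Lemma~\ref{l:minor} applied to
$\eta=\eta_0$. None of them depends on an initial condition.

Let $\mu(dx,dw)=\mu^w(dx)\,\Wien(dw)$ be a generalised initial condition. In the
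definition of $\Law\mu$, the past $w_0$ is a function of $B|_{\R_-}$ by
\eqref{e:past}, and the conditional law of $x_0$ given $B$ is $\mu^{w_0}$. We
therefore obtain the correct joint law of $(x_0,B)$ by setting $\sigma B=Z+\xi$
and then, given $(Z,\xi)$, drawing $x_0$ from $\mu^{w_0}$. Because $\xi$ vanishes
on $\R_-$, the past $w_0$ is a function of $Z$ alone. Hence $(x_0,Z)$ is
independent of $(\eta_k)_{k\ge0}$. It follows that, conditionally on $Z$,
\[
x_{k+1}=\Phi(x_k,\Delta_kZ+\eta_kh)
\]
is a time-inhomogeneous Markov chain. Its transition kernels $P_k$ depend
measurably on $Z$ and do not depend on $\mu$.

We now couple the chain $(x_k)$ for $\mu$ with the chain $(y_k)$ for $\mu_*$,
using the same $Z$ for both. Given $Z$, draw $x_0$ and $y_0$ independently from
$\mu^{w_0}$ and $\mu_*^{w_0}$. Call the time $k$ \emph{good} if
\[
|x_k|\le R\;,\qquad|y_k|\le R\;,\qquad\|\Delta_kZ\|\le R\;.
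\]
At a good time, both $P_k(x_k,\cdot)$ and $P_k(y_k,\cdot)$ dominate $pU$, by
Lemma~\ref{l:minor}. The pair moves as follows.
\begin{itemize}
\item If $x_k=y_k$, both chains make the same step, drawn from $P_k(x_k,\cdot)$.
\item If $x_k\ne y_k$ and $k$ is good, then with probability $p$ both move to the
same point, drawn from $U$. Otherwise they move independently according to
$(P_k-pU)/(1-p)$.
\item In the remaining case they move independently according to $P_k$.
\end{itemize}
Given $Z$, each component is a Markov chain with kernels $P_k$, so each has the
correct joint law with $Z$.

Let $G_j$ be the number of good times $k<j$. By construction,
$(1-p)^{-G_j}\mathbf 1_{\{x_j\ne y_j\}}$ is a supermartingale in the filtration
generated by $Z$ and the pair up to time $j$. Its expectation is at most $1$, and
therefore
\begin{equation}\label{e:doeblin}
\prob\bigl(x_{2m}\ne y_{2m},\ G_{2m}\ge m/4\bigr)\le(1-p)^{m/4}\;.
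\end{equation}

\section{Proof of the main result}\label{s:proof}

Here is the precise form of Theorems~\ref{t:small} and~\ref{t:large}. The
improvement under \textbf{A2'} is proved in Section~\ref{s:lip}.

\begin{theorem}\label{t:main}
Let $H\in(0,1)$, let $\theta=\min\{1,2-2H\}$, and assume
\textbf{A1}--\textbf{A3}. Then \eqref{e:sde} has exactly one invariant measure
$\mu_*$. There are $C,c,\delta>0$ such that, for all generalised initial
conditions $\mu$ and all $t\ge0$,
\begin{equation}\label{e:main}
\|\Law Q_t\mu-\Law\mu_*\|_\TV
\le2\mu\bigl(\{|x_0|>e^{\delta t}\}\bigr)+Ce^{-ct^\theta}\;.
\end{equation}
\end{theorem}

Since $e^{-ct^\theta}\le C_\gamma t^{-\gamma}$ for every $\gamma>0$, this implies
\cite[Theorem~6.1]{Hai}.

\begin{proof}
Let $\mu_*$ be given by Proposition~\ref{p:exist}. By enlarging $C$ we may assume
$t\ge2$. Put $m=\lfloor t/2\rfloor$, so that $m\ge t/4$. Run the coupling of
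Section~\ref{s:def} up to time $2m$. After that, drive both solutions by the
increments of $Z+\xi$, using the same new variables $(\eta_k)_{k\ge2m}$. The paths
$(x_{t+s})_{s\ge0}$ and $(y_{t+s})_{s\ge0}$ then have laws $\Law Q_t\mu$ and
$\Law\mu_*$, and they coincide if $x_{2m}=y_{2m}$. By \eqref{e:doeblin},
\begin{equation}\label{e:tv}
\|\Law Q_t\mu-\Law\mu_*\|_\TV\le2(1-p)^{m/4}+2\,\prob(G_{2m}<m/4)\;.
\end{equation}

If $G_{2m}<m/4$, then one of the three inequalities
\[
|x_k|>R\;,\qquad|y_k|>R\;,\qquad\|\Delta_kZ\|>R
\]
holds for more than $m/4$ of the integers $k\in[m,2m)$. The first of these three
events involves only the sequence $(x_k)$, which has the law of a solution of
\eqref{e:sde} sampled at integer times. By Lemmas~\ref{l:conc} and~\ref{l:count},
its probability is at most $\mu(\{|x_0|>e^{\kappa m}\})+e^{-cm^\theta}$. In the
same way, the second has probability at most $Ce^{-\kappa m}+e^{-cm^\theta}$,
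because $\mu_*$ has a finite first moment. The third implies
$S_m(Z)>Rm/4\ge Lm$. Now
\[
2S_m(Z)\le S_m(Z+\xi)+S_m(Z-\xi)\;,
\]
and both $Z+\xi$ and $Z-\xi$ have the law of $\sigma B$. So the third event has
probability at most $2e^{-cm^\theta}$. Inserting these bounds into \eqref{e:tv}
gives \eqref{e:main} with $\delta=\kappa/4$.

Letting $t\to\infty$ in \eqref{e:main} shows that $\Law\mu_*$ is the only
stationary solution. In particular, $\Law\mu=\Law\mu_*$ for every invariant $\mu$,
and it remains to check that an invariant $\mu$ is determined by $\Law\mu$. By
invariance, $(x_0,B|_{[-t,0]})$ has the same law as
$(x_t,(B_{t+s}-B_t)_{s\in[-t,0]})$. The latter pair is a function of the path $x$,
since
\[
B_r=\sigma^{-1}\Bigl(x_r-x_0-\int_0^rf(x_s)\,ds\Bigr)\;,\qquad r\ge0\;.
\]
As $t$ is arbitrary, $\Law\mu$ determines the law of $(x_0,B|_{\R_-})$. By
\eqref{e:past} it determines $\mu$.
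\end{proof}

\subsection{Globally Lipschitz drift}\label{s:lip}

The proof of Hairer's theorem is now complete. We finish with the last assertion
of Theorem~\ref{t:large}. The exponent $2-2H$ arose from the need to control the
size of the noise. Under \textbf{A2'}, a change of variables removes $Z$ from all
the estimates.

\begin{proposition}
If \textbf{A1}, \textbf{A2'} and \textbf{A3} hold, then \eqref{e:main} holds with
$\theta=1$ for every $H\in(0,1)$.
\end{proposition}

\begin{proof}
Let $\ell$ be the Lipschitz constant of $f$. Consider the class of jointly
continuous time-dependent drifts $f_t$ such that each $f_t$ satisfies \textbf{A1}
with the constants $C_1,\kappa$, is $\ell$-Lipschitz, and vanishes at the origin.
They satisfy \textbf{A2} with $C_2=\ell$ and $N=1$. The proofs of
Lemmas~\ref{l:apriori}, \ref{l:minor} and~\ref{l:count} use the drift only through
these bounds. Those lemmas therefore hold for the whole class, with the same $K$,
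$R$, $h$ and $p$ for all its members.

Since $0\le h\le1$ and $\eps\le1$, the variable $S_m(\xi)$ is at most
$\sum_{k<2m}|\eta_k/\eps|$, and the vectors $\eta_k/\eps$ are i.i.d.\ with law
$\mathcal N(0,\sigma\sigma^*)$. By Chernoff's bound there are $L,c>0$, independent
of $h$ and $\eps$, such that
\begin{equation}\label{e:chernoff}
\prob(S_m(\xi)>Lm)\le e^{-cm}\;.
\end{equation}
Starting from this $L$, choose $R$, $h$, $\eps$, $Z$ and $p$ as in
Section~\ref{s:def}, for the above class of drifts.

Let $\bar x$ be the solution with drift $f$ that starts at $0$ and is driven by
$Z$. If $x$ is driven by $Z+\xi$, then $\rho=x-\bar x$ solves
\[
d\rho_t=f_t(\rho_t)\,dt+d\xi_t\;,\qquad\rho_0=x_0\;,\qquad
f_t(r)=f(\bar x_t+r)-f(\bar x_t)\;.
\]
For every realisation of $Z$, this drift belongs to our class. Now call $k$ good
if $|x_k-\bar x_k|\le R$ and $|y_k-\bar x_k|\le R$. By Lemma~\ref{l:minor} with
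$z=0$, the coupling can be defined as before, with $U$ translated by
$\bar x_{k+1}$ at step $k$. Thus \eqref{e:tv} still holds. Lemma~\ref{l:count}
with $b=\xi$, together with \eqref{e:chernoff}, gives
\[
\prob(G_{2m}<m/4)\le\mu(\{|x_0|>e^{\kappa m}\})+Ce^{-\kappa m}+2e^{-cm}\;,
\]
and the claim follows.
\end{proof}

\end{document}
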